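# Ricci-flat ALE manifolds as stable singularity models of four-dimensional Ricci flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Ricci-flat ALE manifolds arise as blow-up limits of the Ricci flow for open sets of initial metrics on closed four-manifolds. More generally, consider a metric which is almost Einstein in $L^2$ and whose self-dual curvature operator is negative. Under bounds which place no restriction on the anti-self-dual Weyl curvature, we show that its Ricci flow is immortal and converges, after rescaling, to an Einstein orbifold. Kronheimer's gravitational instantons bubble off at the singular points. If the orbifold is hyperbolic, the curvature behaves like $T^{-2/3+o(1)}$ as the time $T$ tends to infinity. The proof uses neither symmetry nor a parabolic gluing construction.

## 1. Introduction

A singularity model of the Ricci flow $\partial_T\tilde g=-2\mathrm{Ric}_{\tilde g}$ matters for generic initial data only if its formation survives small perturbations. In dimension four, this question is one of the main motivations for the stability theory of Ricci-flat ALE manifolds. Improving on [DK21], Kröncke and Petersen [KP20] proved that integrable ALE manifolds with a parallel spinor are dynamically stable in $L^p\cap L^\infty$ for $1<p<n$. They expected such stability to be closely tied to singularity formation in dimension four. Other approaches to stability are given in [DO23, SW26].

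These results concern flows on the ALE manifold itself. They do not apply to a bubble inside a closed manifold, whose scale changes by an unbounded factor. Flows with ALE bubbles have been found within special classes:

- $U(2)$-invariant flows [App23];
- Kähler flows [GSW16];
- flows obtained by parabolic gluing [BK17, DO24].

The work closest to ours is [DO24]. Deruelle and Ozuch construct finite-dimensional families of immortal flows converging to Einstein orbifolds with negative self-dual curvature operator, and call such orbifolds *orbifold point stable*. To our knowledge, no open set of metrics on a closed manifold was known to produce ALE bubbles.

We show that such open sets exist, and that every orbifold in their stable class attracts one. The singularities form at infinite time. We make no claim about the genericity of finite-time ALE singularities.

### 1.1. Geometric setup

Throughout, $M$ is a closed, connected, oriented four-manifold. We write the curvature operator on $\Lambda^+\oplus\Lambda^-$ as
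$$\mathcal R=\begin{pmatrix}A&B\\B^*&*\end{pmatrix},\qquad A=W^++\frac{\mathrm{scal}}{12},\qquad |\mathring{\mathrm{Ric}}|^2=4|B|^2 .$$
The largest and smallest eigenvalues of $A$ are denoted by $\lambda_+(A)$ and $\lambda_-(A)$. By a *solution* we mean a solution of
$$\partial_tg=-2E,\qquad E:=\mathrm{Ric}+3g. \tag{1.1}$$
Then $\tilde g_T=e^{6t}g_t$, with $T=(e^{6t}-1)/6$, is a Ricci flow.

An *Einstein orbifold* $(O,h)$ is closed, connected and oriented, has isolated singularities, and satisfies $\mathrm{Ric}_h=-3h$. A singular point is *ADE* if its group acts trivially on $\Lambda^+$, that is, lies in $SU(2)$. Let $\Omega_\delta\subset O$ be the complement of the open $\delta$-balls around the singular points.

We write $(M_i,g_i)\to O$ for Gromov–Hausdorff convergence in which the volumes converge and the metrics converge smoothly on each $\Omega_\delta$, via embeddings $\iota_i$ of an exhaustion of the regular part.

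A *Kronheimer space* is a non-flat hyperkähler ALE four-manifold, oriented so that $\Lambda^+$ is flat.

**Definition 1.1.** A *frame* is a section $\Psi$ of $\mathrm{Hom}(\mathbb R^N,\Lambda^+)$, for some $N$, with $\Psi\Psi^*=\mathrm{id}$. Let $\mathrm{fr}(g)$ be the infimum of $\sup_M|\nabla\Psi|$ over all frames. Let $C_S(g)$ be the best constant in
$$\|u\|_{L^4}^2\le C_S\big(\|\nabla u\|_{L^2}^2+\|u\|_{L^2}^2\big).$$
We call $g$ *$K$-controlled* if
$$C_S(g),\quad \mathrm{Vol}(g),\quad \sup_M|A|,\quad \mathrm{fr}(g)\ \le K .$$

These four quantities are continuous in the $C^2$-topology. None of them involves $W^-$. In particular, a $K$-controlled metric may contain arbitrarily small Kronheimer spaces.

### 1.2. Main results

**Theorem 1.2.** *For every $K>0$ there is an $\epsilon>0$ with the following property. Let $(M,g_0)$ be $K$-controlled, with $\chi(M)\le K$ and*
$$\int_M\Big(|\mathrm{Ric}+3g_0|^2+\big(\lambda_+(A)+K^{-1}\big)_+\Big)\,dV\le\epsilon. \tag{1.2}$$
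*Then the solution starting at $g_0$ exists for all $t\ge0$, and $\|E\|_{L^2}$ decays exponentially. As $t\to\infty$, $(M,g_t)$ converges to an Einstein orbifold $(O,h)$ with $A_h<0$ and only ADE singularities.*

*If $O$ has singular points, then $Q(t):=\max_M|\mathrm{Rm}_{g_t}|$ has the following properties.*

*(i) Let $-\mu_1$ and $-\mu_2$ be the largest and the smallest eigenvalue of $A_h$ over all singular points. Then*
$$e^{(2\mu_1-o(1))t}\le Q(t)\le e^{(2\mu_2+o(1))t}.$$

*(ii) If $t_j\to\infty$ and $|\mathrm{Rm}|(x_j,t_j)=Q(t_j)$, then a subsequence of $(M,Q(t_j)g_{t_j},x_j)$ converges smoothly to a Kronheimer space.*

The next theorem shows that every such orbifold occurs, and does so stably.

**Theorem 1.3.** *Let $(O,h)$ be an Einstein orbifold with $A_h<0$ and only ADE singularities. Let $M$ be obtained by replacing each singular point by a Kronheimer space with the same group. Then there is a non-empty $C^2$-open set of metrics on $M$ for which the conclusions of Theorem 1.2 hold with limit $(O,h)$.*

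**Corollary 1.4.** *There are a closed four-manifold $M$ and a non-empty $C^2$-open set of metrics on $M$ whose Ricci flows $\tilde g_T$ are immortal and behave as follows when $T\to\infty$.*

- *$(M,(6T)^{-1}\tilde g_T)$ converges to a singular hyperbolic orbifold.*
- *$\max_M|\mathrm{Rm}_{\tilde g_T}|=T^{-2/3+o(1)}$.*
- *Every blow-up limit at points of maximal curvature is the Eguchi–Hanson manifold.*

Thus the Type III bound $|\mathrm{Rm}|\le C/T$ fails on an open set of flows, although their rescaled limits are non-collapsed and hyperbolic. The exponent $2/3$ is the one found in [DO24] for the glued solutions.

### 1.3. Outline of the proof

We never compare the flow with a model bubble. Instead, we regard $\Lambda^+$ as a bundle whose connection evolves by the Yang–Mills flow. Its curvature consists of $A$ and $B$ only.

**Problem 1.5.** The Lichnerowicz Laplacian of a bubble has a kernel, and its potential $W^-$ blows up.

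The Yang–Mills energy identity gives $\frac{d}{dt}\int|B|^2\le4\int\mathrm{tr}(ABB^*)$, with no error terms. So $B$ decays in $L^2$ as long as $A<0$.

**Problem 1.6.** The evolution of $A$ contains the source $BB^*$, for which we have no pointwise bound.

We let a frame $\Psi$ evolve by the heat equation. The evolution of $|\nabla\Psi|^2$ contains a negative multiple of $|B|^2$. This absorbs the source, and the scalar maximum principle applies. A compactness argument then restores the constants at every later time.

**Problem 1.7.** A bubble could collapse in finite time.

We measure the smallest bubble by the least area $a(t)$ of a cycle with self-intersection $-2$. We show that $a\approx Q^{-1}$ and $|a'|\le Ca$. A sharper version of the same computation gives the rates. It is a rigorous form, valid for all our flows, of the equation $\dot\zeta=2A\zeta$ for the bubble parameters in [DO24], which goes back to Biquard's obstruction [Biq13].

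### 1.4. Structure of the paper

Section 2 contains the short-time estimates, and Section 3 treats small spheres. In Section 4 we study flows near an Einstein orbifold. The main results are proved in Section 5.

An upper bound for $\chi(M)$ is fixed throughout, and all constants may depend on it.

## 2. Short-time estimates

### 2.1. The bundle of self-dual forms

We identify $(TM,g_t)$ with a fixed Euclidean bundle using orthonormal bases that evolve by $\partial_te=E(e)$. Let $D_t$ be the resulting time derivative. Then $\Lambda^+$ is a fixed Euclidean bundle with a time-dependent connection, whose curvature we call $F$.

The first variation of the Levi-Civita connection and the contracted Bianchi identity give
$$\partial_t\nabla=-d_\nabla^*F. \tag{2.1}$$
Up to a universal factor, the components of $F$ are the two-forms $\mathcal R\sigma_a=A\sigma_a+B^*\sigma_a$, where $(\sigma_a)$ is an orthonormal basis of $\Lambda^+$. By Hamilton's equations [Ham86],
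$$D_tA=\Delta A+2(A^2+2A^\#+BB^*)+6A, \tag{2.2}$$
where $A^\#$ is the cofactor matrix.

**Lemma 2.1.** *Every solution satisfies*
$$\frac{d}{dt}\int|B|^2\,dV\le4\int\mathrm{tr}(ABB^*)\,dV, \tag{2.3}$$
$$\frac{d}{dt}\int|\mathrm{scal}+12|\,dV\le8\int|B|^2\,dV-\int\Big(12+\frac{\mathrm{scal}}2\Big)|\mathrm{scal}+12|\,dV. \tag{2.4}$$

*Proof.* The integral $\int(|A|^2+|B|^2)$ is a multiple of the Yang–Mills energy of $\Lambda^+$. By (2.1), the variation of the connection contributes a non-positive term to its derivative. The trace part of $\partial_tg$ contributes nothing, by conformal invariance.

As a derivation, $\mathring{\mathrm{Ric}}$ acts on two-forms by twice the off-diagonal part of $\mathcal R$. Hence the variation $-2\mathring{\mathrm{Ric}}$ changes the squared norm of a fixed two-form $\alpha$ at the rate $8\langle B\alpha^-,\alpha^+\rangle$. Summing over $\alpha=\mathcal R\sigma_a$ gives
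$$\frac d{dt}\int\big(|A|^2+|B|^2\big)\le8\int\mathrm{tr}(ABB^*).$$
The integral $\int(|A|^2-|B|^2)$ is a multiple of $p_1(\Lambda^+)$, so it is constant. This proves (2.3).

Inequality (2.4) follows from
$$(\partial_t-\Delta)(\mathrm{scal}+12)=8|B|^2+\tfrac12\mathrm{scal}\,(\mathrm{scal}+12),\qquad \partial_t\,dV=-(\mathrm{scal}+12)\,dV. \qquad\square$$

Perelman's monotonicity formula [Per02] reads
$$\mu(g_s,\theta)\ge\mu\big(g_0,\,e^{6s}\theta+(e^{6s}-1)/6\big). \tag{2.5}$$
We also use two facts from [Zha07, Ye15], valid when the scalar curvature is bounded. An upper bound for $C_S$ gives a lower bound for $\inf_{\theta\le2}\mu(g,\theta)$. Conversely, a lower bound for $\inf_{\theta\le1}\mu(g,\theta)$ gives an upper bound for $C_S$.

The next lemma is the main pointwise estimate. It starts from the fact that torsion satisfies a heat equation when a harmonic flow is coupled to the Ricci flow, as in [FFLMS26].

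**Lemma 2.2.** *There is a universal constant $C_0$, and for every $K$ there are $s_0,K'>0$, with the following property. Let $g_t$, $t\in[0,T)$, $T\le s_0$, be a solution with $g_0$ $K$-controlled. Let $\Psi$ solve $D_t\Psi=\Delta\Psi$, starting at a frame with $|\nabla\Psi|\le2K$. Then:*

*(i) $\frac12\le\Psi\Psi^*\le1$ and $|\nabla\Psi|\le K'$.*

*(ii) Each of the functions*
$$u=|\nabla\Psi|^2,\qquad u=f(A)+C_0|\nabla\Psi|^2\quad\text{with }f\in\{\lambda_+,-\lambda_-,\mathrm{tr},-\mathrm{tr}\}, \tag{2.6}$$
*satisfies $(\partial_t-\Delta)u\le K'$ in the barrier sense.*

*(iii) Every $g_t$ is $K'$-controlled, and $\|E_t\|_{L^2}^2\le K'\big(\|E_0\|_{L^2}^2+\|E_0\|_{L^2}\big)$.*

*Proof.* Put $\tau=\nabla\Psi$. Then $d_\nabla\tau=F\Psi$, so that $d_\nabla^*d_\nabla\tau=(d_\nabla^*F)\Psi+F*\tau$. By (2.1),
$$\partial_t\tau=-d_\nabla d_\nabla^*\tau-(d_\nabla^*F)\Psi=-(d_\nabla d_\nabla^*+d_\nabla^*d_\nabla)\tau+F*\tau .$$
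The Weitzenböck formula for $\Lambda^+$-valued one-forms involves only $\mathrm{Ric}$ and $F$, and $|\mathrm{Ric}|\le C|F|$. Therefore
$$(\partial_t-\Delta)|\tau|^2\le-2|\nabla\tau|^2+C(1+|F|)|\tau|^2 .$$
As long as $\Psi\Psi^*\ge\frac12$, the identity $F\Psi=d_\nabla\tau$ gives $|F|\le C|\nabla\tau|$. We obtain
$$(\partial_t-\Delta)|\tau|^2\le-c|F|^2+C(1+|\tau|^4) \tag{2.7}$$
with universal constants $c,C>0$. Moreover,
$$-2|\tau|^2\le(D_t-\Delta)(\Psi\Psi^*)\le0 .$$
The maximum principle now gives (i), for a suitable $s_0\le\frac1{12}$.

Each $f$ in (2.6) is convex, Lipschitz and invariant under rotations. By (2.2), $(\partial_t-\Delta)f(A)\le C(1+|F|^2)$. Together with (2.7), this proves (ii).

By (ii), $A$ is bounded, and hence so are $\mathrm{scal}=4\,\mathrm{tr}A$ and the volume. The section $(\Psi\Psi^*)^{-1/2}\Psi$ is a frame with derivative at most $C|\tau|$. The Sobolev constant is bounded by (2.5). The estimate for $E$ follows from Lemma 2.1, since $|E|^2=4|B|^2+\frac14(\mathrm{scal}+12)^2$. $\square$

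### 2.2. Consequences of the scalar curvature bound

Let $r(x,t)$ be the largest $r\le1$ such that $|\mathrm{Rm}_{g_t}|\le r^{-2}$ on $B_{g_t}(x,r)$. Controlled solutions have bounded scalar curvature and bounded entropy. We collect the known results on such flows that we need.

**Proposition 2.3.** *Consider solutions on $[-1/K,1/K]$ which are $K$-controlled and satisfy $\|E\|_{L^2}\le K$ at every time. The constants below depend only on $K$ and on the order $k$.*

*(i) We have $\int|\mathrm{Rm}|^2\le C$, and $C^{-1}r^4\le\mathrm{Vol}\,B(x,r)\le Cr^4$ for $r\le1$, at time $0$. Non-negative subsolutions $w$ of the heat equation satisfy $\sup w_s\le Cs^{-2}\|w_0\|_{L^1}$ for $s>0$.*

*(ii) If $r(x,0)\ge r$, then $|\nabla^k\mathrm{Rm}|\le C_kr^{-2-k}$ on $B_{g_0}(x,r/C)\times[-r^2/C,r^2/C]$.*

*(iii) For a sequence of such solutions with $\|E_0\|_{L^2}\to0$, a subsequence of the time-zero slices converges to an Einstein orbifold.*

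*The assertions in (i) and (ii) about times $t\le0$ only require the solution on $[-1/K,0]$.*

Part (i) combines the Gauss–Bonnet formula, non-collapsing [Per02], non-inflating [Zha12] and Moser iteration. Part (ii) combines forward pseudolocality [Per02, §10], backward pseudolocality [BZ17, Theorem 1.5] and Shi's estimates.

In (iii), convergence to a $C^0$-orbifold is [CW12, Theorem 1]; see also [BZ17]. The limit is Einstein, hence a smooth orbifold by [BKN89]. Curvature cannot concentrate at a manifold point of the limit. Indeed, the outermost bubble there would be a non-flat Ricci-flat orbifold asymptotic to $\mathbb R^4$, contradicting the Bishop–Gromov inequality.

By (ii) and interpolation, we also have
$$|\nabla^kE|(x,t)\le C(K,k,r)\,\|E_t\|_{L^2}^{1/2}\qquad\text{whenever }r(x,t)\ge r. \tag{2.8}$$

## 3. Small spheres

Let $a(t)$ be the least $g_t$-mass of an integral two-cycle whose homology class has square $-2$. If such classes exist, the minimum is attained by the Federer–Fleming compactness theorem, and $a$ is locally Lipschitz. We refer to [Sim83] for this theorem, the monotonicity formula and Allard's theorem.

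We use the following facts from [Kro89].

- The second homology of a Kronheimer space is a negative definite ADE root lattice.
- Every root is represented by a compact holomorphic curve for one of the complex structures.
- Every compact holomorphic curve is a sum of smooth rational curves of self-intersection $-2$.

**Lemma 3.1.** *For every $K$ there are $Q_0$ and $C$ with the following property. Consider a solution on $[t-1/K,t]$ which is $K$-controlled and satisfies $\|E\|_{L^2}\le K$. If $Q(t)\ge Q_0$, then*
$$C^{-1}\le a(t)Q(t)\le C,$$
*and every cycle attaining $a(t)$ is an embedded minimal sphere of multiplicity one.*

*Along any sequence of such slices with $Q\to\infty$, all pointed limits at scale $Q^{-1/2}$ are $\mathbb R^4$ or Kronheimer spaces. The minimizing spheres subconverge smoothly inside a Kronheimer space.*

*Proof.* It suffices to prove the assertions along a subsequence of any sequence with $Q\to\infty$. Rescale so that $Q=1$.

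By Proposition 2.3, the slices subconverge smoothly for any choice of base points. Each limit has Euclidean volume growth and finite $\int|\mathrm{Rm}|^2$. The rescaled frames have derivative $O(Q^{-1/2})$, so $\Lambda^+$ has a parallel trivialization in the limit. By [BKN89], each limit is $\mathbb R^4$ or a Kronheimer space.

At points of maximal curvature the limit is not flat, so it contains a sphere of self-intersection $-2$. Hence the rescaled values of $a$ are bounded above.

Let $S$ be a minimizer. By the monotonicity formula, its mass is bounded below, and its support lies in a bounded number of unit balls. Group these balls into clusters whose mutual distances tend to infinity. Each cluster converges, together with its mass, to a non-zero compact cycle in a limit space. This cycle minimizes mass in its homology class. The class is therefore non-zero and has square at most $-2$. The squares add up to $-2$, so there is only one cluster, and its class is a root.

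This root has a calibrated representative. Hence the limit cycle is calibrated too, and is a sum $\sum m_jC_j$ of smooth holomorphic spheres. Each $C_j$ gives a competitor for $a$, so
$$\mathrm{Area}(C_j)\ge\sum_lm_l\,\mathrm{Area}(C_l).$$
The sum thus consists of one sphere with multiplicity one. By Allard's theorem, $S$ is a smooth graph over this sphere far out in the sequence. $\square$

Following minimal spheres along the flow is an idea of Hamilton [Ham95]. The Gauss–Bonnet computation below is related to [MW93].

**Lemma 3.2.** *Let $S\subset(M,g_t)$ be an embedded minimal sphere of self-intersection $-2$, with unit tangent bivector $\xi$. Put $n=\sqrt2\,\xi^+$. Let $\Psi$ be a frame with $|\nabla\Psi|\le k$ along $S$. Then*
$$\left|\frac d{dt}\mathrm{Area}(S)-\int_S\Big(2\langle An,n\rangle-\frac{\mathrm{scal}+12}{2}\Big)\right|\le Ck^2\,\mathrm{Area}(S),$$
*where $C$ is universal.*

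*Proof.* We have $\mathrm{tr}_S\mathrm{Ric}=\frac12\mathrm{scal}+4\langle B\xi^-,\xi^+\rangle$ and $\langle B\xi^-,\xi^+\rangle=\langle\mathcal R\xi,\xi^+\rangle-\frac12\langle An,n\rangle$. Hence
$$\frac d{dt}\mathrm{Area}(S)=\int_S\Big(2\langle An,n\rangle-\frac{\mathrm{scal}+12}2\Big)-4I,\qquad I:=\int_S\langle\mathcal R\xi,\xi^+\rangle .$$
Let $n\times$ denote the cross product with $n$ on $\Lambda^+$. Up to a non-zero universal factor, $I$ equals
$$\int_S\langle F,n\times\rangle=\int_S\langle d_\nabla\nabla\Psi,\,n\times\Psi\rangle .$$
Integration by parts gives
$$|I|\le Ck\int_S\big(|\nabla n|+k\big). \tag{3.1}$$

The plane bundle $n^\perp\subset\Lambda^+|_S$ is isomorphic to $TS\otimes_{\mathbb C}NS$, so it has degree $2-2=0$. By the Gauss equation and the Chern–Weil formula for $n^\perp$, the number $I$ is a non-zero universal multiple of
$$\int_S\langle n,\nabla_1n\times\nabla_2n\rangle .$$
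Since $S$ is minimal, $\nabla_2n=\pm\,n\times\nabla_1n$ with a fixed sign [ES85]. Hence $|I|=c\int_S|\nabla n|^2$ with $c>0$. Together with (3.1), this gives $|I|\le Ck^2\mathrm{Area}(S)$. $\square$

If $S$ attains $a(t)$, then $a(t')\le\mathrm{Area}_{t'}(S)$ for all $t'$, with equality at $t'=t$. Consequently,
$$a'(t)=\frac d{dt}\mathrm{Area}(S)\qquad\text{wherever $a$ is differentiable.} \tag{3.2}$$

**Proposition 3.3.** *A solution on a finite interval $[0,T)$ which is $K$-controlled and satisfies $\|E\|_{L^2}\le K$ extends beyond $T$. In particular, the solution in Lemma 2.2 exists on $[0,s_0]$.*

*Proof.* Enlarge $K$ so that $1/K\le T/2$. On every subinterval of $[T/2,T)$ on which $Q\ge Q_0$, Lemmas 3.1 and 3.2 and (3.2) give $|a'|\le Ca$ and $C^{-1}\le aQ\le C$. Hence $Q$ is bounded on $[T/2,T)$, and the solution extends. $\square$

The proposition also follows from the general extension theorem for four-dimensional flows with bounded scalar curvature [OAI26]. We do not use that theorem.

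## 4. Flows near an Einstein orbifold

In this section, $\delta$ is always so small that the $2\delta$-balls around the singular points of $O$ are disjoint geodesic balls.

**Lemma 4.1.** *Let $O$ and $O'$ be Einstein orbifolds of equal volume. Every local isometry from the interior of $\Omega_\delta\subset O$ to the regular part of $O'$ extends to an isometry $O\to O'$.*

*Proof.* Extend the map along the inward radial geodesics of each removed ball, using that orbifold geodesics in $O'$ exist for all time. Einstein metrics are real analytic. So the inner products of corresponding Jacobi fields agree along these geodesics, because they agree initially. We obtain a local isometry of orbifolds $\phi:O_{\rm reg}\to O'$, which extends continuously to $O$.

The set $\phi(O_{\rm reg})$ is open and has finite boundary. The complement of a finite set in $O'$ is connected, so $\phi$ is surjective. Since the volumes agree, almost every point has exactly one preimage. As $\phi$ is open on $O_{\rm reg}$, it is injective there, and it maps no regular point to a singular one. Passing to completions proves the claim. $\square$

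The next lemma shows that the constants in Definition 1.1 return to values determined by the limit, regardless of the bound we start with.

**Lemma 4.2.** *Let $g^i_t$ be $K$-controlled solutions on $M_i\times[-1/K,1/K]$, with $\sup_t\|E^i_t\|_{L^2}\to0$ and $(M_i,g^i_0)\to(O,h)$. Then all singular points of $O$ are ADE.*

*There is a constant $K_O$, independent of $K$, with the following property. For every $\eta\in(0,1)$ there are $\delta,s_1>0$, depending only on $O$, $K$ and $\eta$, such that for each $s\in(0,s_1]$ and all large $i$:*

*(i) The metric $g^i_s$ is $K_O$-controlled, with $\lambda_+(A)\le\max_O\lambda_+(A_h)+\eta$ and $|\mathrm{scal}+12|\le\eta$.*

*(ii) It has a frame $\Psi$, with $N$ depending only on $O$, such that*
$$|\nabla\Psi|\le\eta,\qquad\lambda_-(A_h(p))-\eta\le A\le\lambda_+(A_h(p))+\eta$$
*on the component of $M_i\setminus\iota_i(\Omega_\delta)$ corresponding to any singular point $p$.*

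*Proof.* **Step 1: choice of initial frames.** Take a frame for $g^i_0$ with derivative at most $2K$. On a set of diameter much smaller than $1/K$, its restriction to a suitable three-plane in $\mathbb R^N$ is almost isometric. Orthonormalizing gives an orthonormal basis $\sigma^i$ of $\Lambda^+$ with $|\nabla\sigma^i|\le CK$.

Apply this to the region of $M_i$ which converges to a small ball around a singular point $p$. In the limit, we get a Lipschitz basis of $\Lambda^+$ on the orbifold chart which is invariant under the group of $p$. So this group acts trivially on $\Lambda^+$, and $p$ is ADE.

Hence $O$ has a smooth frame $\Psi_h$ which, near each singular point, consists of an orthonormal basis $\sigma_h$ and zeros. The group of $p$ fixes no non-zero covector, so
$$\nabla\Psi_h(p)=0 . \tag{4.1}$$

Transfer $\Psi_h$ to $M_i$ using $\iota_i$ and the canonical isometry between the self-dual bundles of nearby metrics. Choose $\sigma^i$ with the orientation of $\sigma_h$. On the annulus between the radii $\rho$ and $2\rho$ around $p$, the bases $\sigma^i$ and $\sigma_h$ differ by $O(\rho)$ after a constant rotation. We can therefore interpolate between them with derivative bounded by $C(K,O)$.

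Let $\rho=\rho_i\to0$ slowly. We obtain frames $\Psi^i_0$ with $|\nabla\Psi^i_0|\le C(K,O)$, which converge smoothly to $\Psi_h$ on each $\Omega_\delta$.

**Step 2: pointwise bounds.** Evolve $\Psi^i_0$ by the heat equation, and apply Lemma 2.2 with an enlarged constant. Let $u^i$ be one of the functions (2.6), and let $u_h$ be the corresponding continuous function on $O$.

Fix $\eta'>0$. For small $\delta$, there is a smooth function $v$ on $O$ which is constant on each ball $B(p,2\delta)$ and satisfies $u_h\le v\le u_h+\eta'$. Transfer $v$ to $M_i$ by $\iota_i$, extending it by the same constants.

By Proposition 2.3(ii) and (2.8), $\iota_i^*g^i_t\to h$ smoothly on $\Omega_\delta$, uniformly for $0\le t\le s_1(K,O,\delta)$. Thus $\Delta v$ is bounded for these times. For some $C'=C'(K,O,v)$, the function
$$w^i=(u^i-v-C't)_+$$
is therefore a subsolution of the heat equation.

We have $\|w^i_0\|_{L^1}\to0$. Indeed, $u^i$ is bounded and converges to $u_h$ on the regular part, and the volumes converge. Proposition 2.3(i) gives
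$$u^i_s\le v+C's+o(1).$$
Shrink $s_1$ so that $C's_1\le\eta'$, and take $\eta'$ and $\delta$ small. By (4.1), we obtain (ii) for the normalized frame, as well as the curvature bounds in (i) near the singular points. On $\Omega_\delta$, these curvature bounds follow from smooth convergence. The choice $u=|\nabla\Psi|^2$ also bounds $\mathrm{fr}(g^i_s)$ in terms of $O$.

**Step 3: the Sobolev constant.** If $\theta_i\to\theta\in[s,2]$, we claim that
$$\liminf_i\mu(g^i_0,\theta_i)\ge\mu(h,\theta).$$
Let $\varphi_i$ be the $L^2$-normalized minimizers of Perelman's functional. They are bounded in $H^1$ by the logarithmic Sobolev inequality, and hence in $L^4$. So the integrals of $\varphi_i^2$, $\mathrm{scal}\,\varphi_i^2$ and $\varphi_i^2\log\varphi_i^2$ do not concentrate on sets of small volume, and they converge along a subsequence. The Dirichlet integral is lower semicontinuous, which proves the claim.

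By (2.5),
$$\inf_{\theta\le1}\mu(g^i_s,\theta)\ge\inf_{\theta\le2}\mu(h,\theta)-o(1).$$
Since $|\mathrm{scal}+12|\le1$, this bounds $C_S(g^i_s)$ in terms of $O$. $\square$

## 5. Long-time existence and convergence

Both main theorems follow from the next statement.

**Proposition 5.1.** *Let $(O,h)$ be an Einstein orbifold with $A_h<0$, and let $\Omega=\Omega_{\delta_0}$ with $\delta_0$ as in Section 4. Let $g^i_t$ be $K$-controlled solutions on $M_i\times[-1/K,1/K]$, with $\sup_t\|E^i_t\|_{L^2}\to0$ and $\mathrm{Vol}(g^i_0)\to\mathrm{Vol}(h)$.*

*Suppose there are embeddings $\jmath_i:\Omega\to M_i$ such that $\jmath_i^*g^i_0\to h$ uniformly and $r(\cdot,0)$ has a uniform positive lower bound on $\jmath_i(\Omega)$.*

*Then, for all large $i$, the conclusions of Theorem 1.2 hold for $g^i_t$ with limit $O$. Moreover, the curvature stays bounded on $\jmath_i(\Omega)$.*

We prove this in the next three subsections. Put $\lambda_O=\max_O\lambda_+(A_h)<0$.

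### 5.1. Long-time existence

By Proposition 2.3(iii) and Lemma 4.1, $(M_i,g^i_0)\to O$.

By Proposition 2.3(ii), there are $r_1,s_2>0$ such that $r(\cdot,t)\ge2r_1$ on $\jmath_i(\Omega)$ for $t\in[0,s_2]$. We choose $r_1$ so small that the curvature radius of $h$ also exceeds $2r_1$ on $\Omega$.

Put $K_1=2K_O$. By Lemma 2.2 and Proposition 3.3, there is a constant $K_2\ge\max(K,K_1)$ such that the flow from any $\max(K,K_1)$-controlled slice exists and is $K_2$-controlled for time $1/K_2$. Let $s\le\min(s_2,1/K_2)$ be an admissible time in Lemma 4.2 for the constant $K_2$ and for $\eta=\min(\frac12,\frac14|\lambda_O|)$.

Let $T_i$ be the supremum of all $T\ge s$ for which the solution exists on $[0,T]$ and satisfies:

- **(a)** for $t\in[s,T]$, the metric $g^i_t$ is $K_1$-controlled, with $\lambda_+(A)\le\lambda_O/2$ and $\mathrm{scal}\ge-18$;
- **(b)** for $t\in[0,T]$, we have $r(\cdot,t)\ge r_1$ on $\jmath_i(\Omega)$.

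By Lemma 4.2, $T_i>s$ for large $i$. On $[s,T_i)$, Lemma 2.1 and (a) give
$$\frac d{dt}\int|B|^2\le2\lambda_O\int|B|^2,\qquad\frac d{dt}\int|\mathrm{scal}+12|\le8\int|B|^2-3\int|\mathrm{scal}+12| .$$
Hence there are $c>0$ and $\epsilon_i\to0$ such that
$$\|E^i_t\|_{L^2}\le\epsilon_ie^{-ct}\qquad\text{on }[0,T_i). \tag{5.1}$$
In particular, if $T_i$ is finite, the solution extends beyond $T_i$ by Proposition 3.3.

By (5.1), the volume converges to $\mathrm{Vol}(h)$ uniformly in $t$. By (b), (2.8) and (5.1),
$$\int_0^{T_i}\sup_{\jmath_i(\Omega)}|E^i_t|\,dt\to0 .$$
So $\jmath_i^*g^i_t\to h$ on $\Omega$, uniformly in space and time.

Now take any finite times $t_i\in[0,T_i]$. By Proposition 2.3(iii), a subsequence of $(M_i,g^i_{t_i})$ converges to an Einstein orbifold $O'$ with the same volume as $O$. By (b), the maps $\jmath_i$ subconverge to a local isometry from the interior of $\Omega$ into the regular part of $O'$. Lemma 4.1 shows that
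$$(M_i,g^i_{t_i})\to O,\quad\text{and $\jmath_i$ subconverges to the restriction of an isometry.} \tag{5.2}$$

Suppose that $T_i<\infty$ along a subsequence. Applying (5.2) with $t_i=T_i$ shows that (b) is strict at $T_i$. Applying (5.2) with $t_i=T_i-s$, and then Lemma 4.2, shows that (a) is strict at $T_i$. This contradicts the definition of $T_i$. Hence $T_i=\infty$ for large $i$.

### 5.2. Identification of the limit

Fix a large $i$. By (5.1), every sequence of times tending to infinity has a subsequence along which the slices converge to an Einstein orbifold. We claim that all these limits are isometric to $O$.

Otherwise, there are such limits $(O_i,h_i)$, not isometric to $O$, for infinitely many $i$. By (5.2), they converge to $O$, smoothly away from its singular points.

**Case 1: the curvatures of the $h_i$ are bounded.** Then a subsequence converges smoothly as orbifolds. On trace-free symmetric tensors, identified with $\Lambda^+\otimes\Lambda^-$, we have
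$$\nabla^*\nabla-2\mathring R=(d_\nabla d_\nabla^*+d_\nabla^*d_\nabla)-2A_h>0 .$$
Here the tensors are viewed as $\Lambda^+$-valued anti-self-dual forms; see [BR09, FKS21]. By Koiso's rigidity criterion [Bes87, Chapter 12], whose proof applies equally to orbifolds, $O_i$ is isometric to $O$ for large $i$. This is a contradiction.

**Case 2: the curvatures are unbounded.** Rescale at points of maximal curvature, which approach a singular point $p$ of $O$. By [BKN89, Ban90], a subsequence converges to a non-flat Ricci-flat ALE orbifold $X$ of order four.

Apply Lemma 4.2(ii), using (5.2), and let $t\to\infty$. This gives numbers $\eta_i\to0$ and Lipschitz frames on $O_i$ such that, on regions exhausting $X$ after rescaling,
$$|\nabla\Psi|\le\eta_i,\qquad A\le\lambda_O+\eta_i .$$
The norms here are the unscaled ones. For a smooth frame, $d(\Psi^*\nabla\Psi)=(\nabla\Psi)^*\wedge\nabla\Psi+\Psi^*F\Psi$. Integrating, and passing to the limit $t\to\infty$, we get
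$$\Big|\int_S\Psi^*F\Psi\Big|\le C\eta_i^2\,\mathrm{Area}(S) \tag{5.3}$$
for every smooth two-cycle $S$ in the regular part of these regions.

In the limit, the frames give a hyperkähler triple $\omega=(\omega_1,\omega_2,\omega_3)$ on $X$. On $O_i$ we have $B=0$, and $A$ and $\Delta A$ are bounded by (2.2). So the unscaled endomorphisms $A$ converge to a bounded harmonic matrix function on $X$. This function is a constant matrix $A_\infty<0$.

Dividing (5.3) by the square of the curvature scale gives $A_\infty\int_S\omega=0$ for every cycle $S$ in the regular part of $X$. The links of the singular points are rational homology spheres. Hence $\omega_1,\omega_2,\omega_3$ are exact on $X$.

As in [BH23], solve $\Delta u=8$ on $X$ with $u=|x|^2+O(|x|^{-1})$. Let $d^c_a$ belong to the complex structure of $\omega_a$, normalized so that $dd^c_a|x|^2=4\omega_a$ on flat space. Then
$$\alpha_a=dd^c_au-4\omega_a$$
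is exact, anti-self-dual and of size $O(|x|^{-3})$. The end of $X$ has vanishing first Betti number, so $\alpha_a$ has a global primitive of size $O(|x|^{-2})$. By Stokes' theorem,
$$\int|\alpha_a|^2=-\int\alpha_a\wedge\alpha_a=0 .$$
The three forms $\alpha_a$ are the components of the trace-free Hessian of $u$. So $\nabla^2u=2g_X$, and $X$ is flat. This is again a contradiction.

We conclude that $(M_i,g^i_t)\to O$ as $t\to\infty$. The singularities of $O$ are ADE by Lemma 4.2.

### 5.3. The blow-up rate

Fix a large $i$ and suppose that $O$ is singular. Then $Q(t)\to\infty$, and Theorem 1.2(ii) follows from Lemma 3.1.

For large $t$, the spheres attaining $a(t)$ lie within distance $o(1)$ of points where the curvature tends to infinity. They therefore approach the singular points of $O$. Apply Lemma 4.2 along arbitrary sequences of times tending to infinity, with $\eta$ arbitrarily small. Along these spheres, we obtain frames and bounds
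$$|\nabla\Psi|=o(1),\qquad \mathrm{scal}+12=o(1),\qquad-\mu_2-o(1)\le A\le-\mu_1+o(1).$$
Lemma 3.2 and (3.2) give
$$-2\mu_2-o(1)\le\frac{a'(t)}{a(t)}\le-2\mu_1+o(1)$$
for almost every $t$. Since $C^{-1}\le aQ\le C$, Theorem 1.2(i) follows. This completes the proof of Proposition 5.1. $\square$

### 5.4. Proofs of the main results

*Proof of Theorem 1.2.* Suppose there are counterexamples $(M_i,g^i_0)$ with fixed $K$ and with $\epsilon_i\to0$ in (1.2). By Lemma 2.2 and Proposition 3.3, their solutions exist and are uniformly controlled on $[0,s_0]$, with $\sup_t\|E^i_t\|_{L^2}\to0$.

By (2.2), there is a constant $C=C(K)$ such that
$$y=\big(\lambda_+(A)+K^{-1}-Ct\big)_+$$
satisfies $(\partial_t-\Delta)y\le2|B|^2$. Hence $\int y\,dV\to0$ at each time in $[0,s_0]$.

Fix $t_1\in(0,s_0/2)$ with $Ct_1\le(2K)^{-1}$. By Proposition 2.3(iii), a subsequence of $(M_i,g^i_{t_1})$ converges to an Einstein orbifold. It satisfies $A_h\le-(2K)^{-1}$. After shifting time by $t_1$ and enlarging $K$, Proposition 5.1 applies and gives a contradiction. $\square$

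*Proof of Theorem 1.3.* We first construct suitable initial metrics. In normal coordinates at a singular point, $h=g_{\rm eucl}+O(|x|^2)$. A Kronheimer metric at scale $\rho$ equals $g_{\rm eucl}+O(\rho^4|x|^{-4})$ on its end [Kro89]. Both expansions may be differentiated. Join the two metrics by a cutoff on the annulus $\rho^{2/3}\le|x|\le2\rho^{2/3}$, and call the result $g^\rho$.

On this annulus, both error terms are $O(|x|^2)$, so the curvature is bounded. Inside it, $A=B=0$. Up to a rotation, the parallel basis of $\Lambda^+$ from the inside agrees on the annulus with a basis $\sigma_h$, as in Lemma 4.2, up to $O(|x|^2)$. Interpolating between them gives frames with bounded derivative.

The Sobolev constants are bounded as well. Indeed, $M$ is covered by a fixed regular region of $O$ and by regions which are uniformly bi-Lipschitz to subsets of the rescaled Kronheimer spaces.

Thus the metrics $g^\rho$ are $K/2$-controlled for a fixed large $K$. The integral in (1.2) is $O(\rho^{8/3})$, and $\mathrm{Vol}(g^\rho)\to\mathrm{Vol}(h)$.

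Fix a small $\delta_0$. Let $\mathcal U_\epsilon$ be the set of metrics $g$ on $M$ which satisfy the bounds in Definition 1.1 and (1.2) strictly, and also
$$|\mathrm{Vol}(g)-\mathrm{Vol}(h)|<\epsilon,\qquad\|g-h\|_{C^2(\Omega_{\delta_0/2})}<\epsilon .$$
This set is $C^2$-open, and contains $g^\rho$ for small $\rho$.

Suppose the conclusion fails for some $g^i_0\in\mathcal U_{\epsilon_i}$ with $\epsilon_i\to0$. As above, the solutions are uniformly controlled on $[0,s_0]$, and $\sup_t\|E^i_t\|_{L^2}\to0$.

By forward pseudolocality, their curvatures are uniformly bounded near $\Omega_{\delta_0}$ on a fixed interval $[0,t_1]$, with $t_1<s_0/2$. On $\Omega_{\delta_0}$, the tensors $E^i_t$ are thus bounded, and they tend to zero for each $t>0$ by (2.8). Hence $g^i_{t_1}\to h$ uniformly on $\Omega_{\delta_0}$. Proposition 5.1, with $\jmath_i$ the inclusion, gives a contradiction. $\square$

*Proof of Corollary 1.4.* We need a closed hyperbolic orbifold whose singular set is non-empty and consists of points modelled on $\mathbb R^4/\{\pm1\}$. We recall a standard construction.

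The $\mathbb Z[\sqrt2]$-points of the identity component of $SO(x_1^2+\dots+x_4^2-\sqrt2\,x_0^2)$ form a cocompact lattice. It contains the point reflection $\sigma=\mathrm{diag}(-1,-1,-1,-1,1)$. Its principal congruence subgroup $G$ of level $3$ is torsion-free.

Every non-trivial torsion element of $G\langle\sigma\rangle$ is an involution congruent to $\sigma$ modulo $3$. It therefore has a four-dimensional $(-1)$-eigenspace, and is a point reflection. So $O=\mathbb H^4/G\langle\sigma\rangle$ has the required form, with $A_h=-\mathrm{id}$.

Apply Theorem 1.3. Since $\mu_1=\mu_2=1$, we have $Q(t)=e^{2t+o(t)}$. Since $\tilde g_T=(1+6T)g_t$ and $1+6T=e^{6t}$, this gives the first two assertions.

The curvature stays bounded on $\Omega_{\delta_0}$. So the compact core of any blow-up limit embeds in a component of $M\setminus\Omega_{\delta_0}$, which is a disc bundle over $S^2$. The intersection form of the limit is non-degenerate, so its root lattice has rank one. By [Kro89], the limit is the Eguchi–Hanson manifold. $\square$

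## References

- **[App23]** A. Appleton, *Eguchi–Hanson singularities in U(2)-invariant Ricci flow*, Peking Math. J. 6 (2023).
- **[Ban90]** S. Bando, *Bubbling out of Einstein manifolds*, Tohoku Math. J. 42 (1990).
- **[Bes87]** A. Besse, *Einstein manifolds*, Springer, 1987.
- **[BH23]** O. Biquard, H.-J. Hein, *The renormalized volume of a 4-dimensional Ricci-flat ALE space*, J. Differential Geom. 123 (2023).
- **[Biq13]** O. Biquard, *Désingularisation de métriques d'Einstein I*, Invent. Math. 192 (2013).
- **[BK17]** S. Brendle, N. Kapouleas, *Gluing Eguchi–Hanson metrics and a question of Page*, Comm. Pure Appl. Math. 70 (2017).
- **[BKN89]** S. Bando, A. Kasue, H. Nakajima, *On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth*, Invent. Math. 97 (1989).
- **[BR09]** O. Biquard, Y. Rollin, *Wormholes in ACH Einstein manifolds*, Trans. Amer. Math. Soc. 361 (2009).
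- **[BZ17]** R. Bamler, Q. S. Zhang, *Heat kernel and curvature bounds in Ricci flows with bounded scalar curvature*, Adv. Math. 319 (2017).
- **[CW12]** X. Chen, B. Wang, *Space of Ricci flows I*, Comm. Pure Appl. Math. 65 (2012).
- **[DK21]** A. Deruelle, K. Kröncke, *Stability of ALE Ricci-flat manifolds under Ricci flow*, J. Geom. Anal. 31 (2021).
- **[DO23]** A. Deruelle, T. Ozuch, *Dynamical (in)stability of Ricci-flat ALE metrics along the Ricci flow*, Calc. Var. 62 (2023).
- **[DO24]** A. Deruelle, T. Ozuch, *Orbifold singularity formation along ancient and immortal Ricci flows*, arXiv:2410.16075.
- **[ES85]** J. Eells, S. Salamon, *Twistorial construction of harmonic maps of surfaces into four-manifolds*, Ann. Scuola Norm. Sup. Pisa 12 (1985).
- **[FFLMS26]** D. Fadel, U. Fowdar, E. Loubeau, A. Moreno, H. Sá Earp, *Flows of geometric structures II*, arXiv:2607.23231.
- **[FKS21]** J. Fine, K. Krasnov, M. Singer, *Local rigidity of Einstein 4-manifolds satisfying a chiral curvature condition*, Math. Ann. 379 (2021).
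- **[GSW16]** B. Guo, J. Song, B. Weinkove, *Geometric convergence of the Kähler–Ricci flow on complex surfaces of general type*, IMRN (2016).
- **[Ham86]** R. Hamilton, *Four-manifolds with positive curvature operator*, J. Differential Geom. 24 (1986).
- **[Ham95]** R. Hamilton, *The formation of singularities in the Ricci flow*, Surveys in Differential Geometry II (1995).
- **[KP20]** K. Kröncke, O. Petersen, *Convergence of the Ricci flow to Ricci-flat ALE manifolds and positive scalar curvature rigidity*, arXiv:2009.11854.
- **[Kro89]** P. Kronheimer, *The construction of ALE spaces as hyper-Kähler quotients*, and *A Torelli-type theorem for gravitational instantons*, J. Differential Geom. 29 (1989).
- **[MW93]** M. Micallef, J. Wolfson, *The second variation of area of minimal surfaces in four-manifolds*, Math. Ann. 295 (1993).
- **[OAI26]** OpenAI, *Bounded scalar curvature and smooth extension of four-dimensional Ricci flow*, preprint, 2026.
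- **[Per02]** G. Perelman, *The entropy formula for the Ricci flow and its geometric applications*, arXiv:math/0211159.
- **[Sim83]** L. Simon, *Lectures on geometric measure theory*, Australian National University, 1983.
- **[SW26]** M. Stolarski, A. Waldron, *Integrable deformations and stability of the Ricci flow*, arXiv:2604.15198.
- **[Ye15]** R. Ye, *The logarithmic Sobolev and Sobolev inequalities along the Ricci flow*, Commun. Math. Stat. 3 (2015).
- **[Zha07]** Q. S. Zhang, *A uniform Sobolev inequality under Ricci flow*, IMRN (2007).
- **[Zha12]** Q. S. Zhang, *Bounds on volume growth of geodesic balls under Ricci flow*, Math. Res. Lett. 19 (2012).
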